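\documentclass[11pt,letterpaper]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\AC}{\mathrm{AC}^0}
\newcommand{\MOD}{\mathrm{MOD}_2}

\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\ceil}[1]{\lceil#1\rceil}

\DeclareMathOperator{\wt}{wt}

\begin{document}

\title[Bent functions and circuits of linear functions]{Bent functions and constant-depth circuits of linear functions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Bent functions are the Boolean functions that are hardest to approximate by a single linear function. It is a long-standing question whether the simplest of them, the inner product function, can be computed by a small constant-depth circuit whose inputs are arbitrary linear functions. We prove that such a circuit of depth~$h$ needs $\exp(\Omega(n^{1/(4h-2)}))$ gates, even to agree with the inner product function in $n$ variables on $51\%$ of all points. This proves a conjecture of Servedio and Viola from 2012. We also obtain exponential lower bounds for all Maiorana-McFarland bent functions and for all highly nonlinear functions of bounded degree.
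\end{abstract}

\maketitle

\section{Introduction and results}

Let $d(F,G)$ be the number of points at which two Boolean functions $F,G:\FF_2^n\to\FF_2$ differ. The \emph{nonlinearity} of $F$ is the minimum of $d(F,G)$ over all affine functions $G$. Its largest possible value is the covering radius~$\rho_n$ of the first order Reed-Muller code, which satisfies
\[
\rho_n=2^{n-1}-(1+o(1))\,2^{n/2-1}.
\]
For odd $n$, this was conjectured by Patterson and Wiedemann~\cite{PatWie} and proved by Schmidt~\cite{Sch}. For even $n$, it holds without the error term. The extremal functions are then the \emph{bent} functions~\cite{Rot}, whose standard example is the \emph{inner product function}
\[
I_n(u,v)=u_1v_1+\cdots+u_{n/2}v_{n/2}.
\]
\par
Approximation by one affine function is thus understood asymptotically. We study what can be achieved by combining many of them. A \emph{circuit} of \emph{size} $s$ is a sequence of $s$ Boolean functions on $\FF_2^n$, called \emph{gates}, each of which is the conjunction or the disjunction of a set of \emph{inputs}. An input is an affine function, an earlier gate, or the complement of an earlier gate, and the number of affine inputs is not restricted. A gate has \emph{depth}~$1$ if it uses no earlier gate. Otherwise its depth is one more than the largest depth of a gate that it uses. Let $\cC_n(h,s)$ be the set of gates of depth at most $h$ in circuits of size at most~$s$. For constant $h$ and $s$ polynomial in $n$, this gives the class known as $\AC\circ\MOD$.
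\par
Servedio and Viola~\cite{SerVio} conjectured that the inner product function is not in this class. The problem arose from matrix rigidity, and is also of interest in cryptography~\cite{AkaBogGuoKamRos},~\cite{FilIshKapKin}. The two classical methods for constant-depth circuits do not apply to it. Fixing variables at random does not simplify the affine inputs, and the method of Razborov~\cite{Raz} and Smolensky~\cite{Smo} only excludes functions that are far from polynomials of small degree over~$\FF_2$, whereas $I_n$ is quadratic.
\par
For $h=2$, exponential size is needed to compute $I_n$ exactly~\cite{Juk},~\cite{CohShi}. For larger depth, the best lower bounds known to us are those of Cheraghchi, Grigorescu, Juba, Wimmer, and Xie~\cite{CheGriJubWimXie}, which are nearly quadratic for $h=3$ and slightly superlinear for $h>3$. Huang, Ivanov, and Viola~\cite{HuaIvaVio} showed that a good approximation to $I_n$ by a small circuit of depth~$2$ would already refute the conjecture. Our main result proves the conjecture, and also rules out approximations.

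\begin{theorem}
\label{thm:main}
Let $F$ be a quadratic bent function in $n\ge4$ variables. Then every $G\in\cC_n(h,s)$ satisfies
\[
\frac{d(F,G)}{2^n}\ge\frac12-\frac{(3\ceil{\log_2(sn)})^{2h-1}}{\sqrt n}.
\]
In particular, if $I_n\in\cC_n(h,s)$, then $\log_2(2sn)\ge\frac16\,n^{1/(4h-2)}$.
\end{theorem}

The usual subdivision of the variables into blocks gives, for fixed $h\ge2$, circuits for $I_n$ of size $\exp(O(n^{1/(h-1)}))$. Hence the smallest size is $\exp(n^{\Theta(1/h)})$. Since $I_n$ is a parity of conjunctions, Theorem~\ref{thm:main} also shows that constant-depth circuits become exponentially weaker when their parity gates are confined to the bottom layer. By fixing $y$, we see that the same bounds hold for every function of the form $F(y)+I_n(u,v)$. These are the functions used in~\cite{Sch} to pass from one odd number of variables to all larger ones.
\par
One may ask whether large nonlinearity alone forces large circuits. Indeed Akavia, Bogdanov, Guo, Kamath, and Rosen~\cite{AkaBogGuoKamRos} conjectured that every function in $\AC\circ\MOD$ has correlation at least $\exp(-(\log n)^{O(1)})$ with an affine function. We answer the question for two classes of functions. The first contains all bent functions of Maiorana-McFarland type (see~\cite{Car}), which arise for $\ell=m$ and can have degree as large as~$n/2$.

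\begin{theorem}
\label{thm:mm}
Let $n=\ell+m$ with $m\ge4$, let $\pi:\FF_2^m\to\FF_2^\ell$ be injective, and let $\phi:\FF_2^m\to\FF_2$ be arbitrary. Put $F(u,v)=u\cdot\pi(v)+\phi(v)$. Then every $G\in\cC_n(h,s)$ satisfies
\[
\frac{d(F,G)}{2^n}\ge\frac18-\frac{(3\ceil{\log_2(sm)})^{2h-1}}{\sqrt m}.
\]
\end{theorem}

The second class consists of the functions of bounded algebraic degree, for which we prove the conjecture of~\cite{AkaBogGuoKamRos}.

\begin{theorem}
\label{thm:degree}
For all positive integers $e$ and $h$, there is a constant $c$ such that, for all $n$ and all $s\ge4$, every $F\in\cC_n(h,s)$ of degree at most $e$ has nonlinearity at most
\[
2^{n-1}\big(1-2^{-(\log_2s)^c}\big).
\]
\end{theorem}

We do not prove this conjecture in general, and our results do not cover all bent functions. Nor do they give new bounds on $\rho_n$ itself.

\section{Proof of main result}

For $a\in\FF_2^n$, write $\chi_a(y)=(-1)^{a\cdot y}$. Every function $f:\FF_2^n\to\QQ$ has the expansion
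\[
f=\sum_{a\in\FF_2^n}\hat f(a)\chi_a,\quad\text{where}\quad\hat f(a)=\frac1{2^n}\sum_{y\in\FF_2^n}f(y)\chi_a(y).
\]
The nonlinearity of $F$ equals $2^{n-1}(1-\max_a\abs{\hat f(a)})$ for $f=(-1)^F$, so that $F$ is bent precisely when all $\hat f(a)$ equal $\pm2^{-n/2}$. We shall exploit that these numbers have large denominators, rather than that they are small.
\par
For an integer $k\ge0$, let $R_k$ be the set of functions $f:\FF_2^n\to\QQ$ such that $2^k\hat f(a)$ is an integer for all $a$. This notion is called granularity in~\cite{GopOdoSerShpWim}. The sets $R_0\subseteq R_1\subseteq\cdots$ are additive groups containing the integer constants, and
\begin{equation}
fg\in R_{j+k}\quad\text{for all $f\in R_j$ and $g\in R_k$}.   \label{eqn:product}
\end{equation}
An affine function $A$, viewed as a function with the integer values $0$ and $1$, equals $(1-(-1)^A)/2$ and so lies in $R_1$. The heart of the proof is the following result.

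\begin{proposition}
\label{pro:main}
Let $F$ be a quadratic bent function in $n$ variables. Then every $p\in R_k$ differs from $(-1)^F$ in at least
\[
\sum_{0\le i<n/2-k}\binom ni
\]
points.
\end{proposition}

Nothing is assumed here about the size of $p$ at the exceptional points. This allows us to use the probabilistic polynomials over the integers of Tarui~\cite{Tar} and Beigel, Reingold, and Spielman~\cite{BeiReiSpi} (see also~\cite{AspBeiFurRud}). The next lemma is their construction, with the affine inputs treated as in~\cite{Raz}.

\begin{lemma}
\label{lem:approx}
Let $G\in\cC_n(h,s)$, let $t\ge\log_2(4s)$ be an integer, and put $k=5^{h-1}t^{2h-1}$. Then some $p\in R_k$ differs from $(-1)^G$ in at most $s\,2^{n-t}$ points.
\end{lemma}
\begin{proof}
Write $k_j=5^{j-1}t^{2j-1}$ and view the gates of a circuit for $G$ as integer-valued functions. We assign to each gate of depth $j$ a random \emph{approximator} in $R_{k_j}$. If a gate has the approximator $q$, then its complement gets $1-q$. By De Morgan's law it is therefore enough to consider a disjunction.
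\par
Let $A_1,\dots,A_t$ be independent and uniformly random $\FF_2$-linear combinations of the affine inputs of this gate. Let $q_1,\dots,q_r$ be the approximators of the other inputs, so that $r\le2s\le2^{t-1}$. For $0\le i<t$ and $1\le l\le4t$, choose a subset $S_{i,l}$ of $\{1,\dots,r\}$ by including each element with probability $2^{-i}$, all choices being independent. The approximator of the gate is
\begin{equation}
1-\prod_{l=1}^t(1-A_l)\cdot\prod_{i=0}^{t-1}\prod_{l=1}^{4t}\bigg(1-\sum_{b\in S_{i,l}}q_b\bigg).   \label{eqn:approximator}
\end{equation}
By~\eqref{eqn:product} this function lies in $R_{k_j}$, since $k_1=t$ and $t+4t^2k_{j-1}\le k_j$ for $j\ge2$.
\par
Fix $y\in\FF_2^n$. Say that the gate \emph{fails} if~\eqref{eqn:approximator}, evaluated at $y$ with the true values of the inputs in place of $q_1(y),\dots,q_r(y)$, is not the value of the gate. If all inputs are $0$, then the gate does not fail. Otherwise it fails only if none of the factors vanishes. If an affine input is $1$, then $A_1(y),\dots,A_t(y)$ are independent uniform bits, and so the gate fails with probability at most~$2^{-t}$. If exactly $w\ge1$ of the other inputs are $1$, put $i=\ceil{\log_2w}$, so that $i<t$. Each $S_{i,l}$ contains exactly one of these inputs with probability $1$ if $w=1$, and with probability
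\[
w2^{-i}(1-2^{-i})^{w-1}\ge\tfrac12(1-2^{-i})^{2^i-1}>\tfrac16
\]
if $w>1$. In this case the gate fails with probability at most $(5/6)^{4t}<2^{-t}$.
\par
If no gate fails, then by induction all approximators are correct at $y$. Hence the approximator $q$ of $G$ is wrong at $y$ with probability at most $s2^{-t}$. For some outcome of the random choices, it is therefore wrong in at most $s\,2^{n-t}$ points, and we take $p=1-2q$.
\end{proof}

To deduce Theorem~\ref{thm:main}, apply Lemma~\ref{lem:approx} with $t=\ceil{\log_2(sn)}$, which is permitted since $n\ge4$. No binomial coefficient $\binom ni$ exceeds $2^n/\sqrt n$, and so Proposition~\ref{pro:main} gives
\[
\frac{d(F,G)}{2^n}\ge\frac1{2^n}\sum_{0\le i<n/2-k}\binom ni-\frac1n\ge\frac12-\frac{k+1/2}{\sqrt n}-\frac1n\ge\frac12-\frac{k+1}{\sqrt n}.
\]
The first assertion follows since
\begin{equation}
k+1\le2\cdot5^{h-1}t^{2h-1}\le(3t)^{2h-1}.   \label{eqn:k}
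\end{equation}
If $F=G$, then $(3t)^{2h-1}\ge\sqrt n/2$, which together with $t\le\log_2(2sn)$ gives the second assertion.

\begin{remark}
The threshold $k\approx\sqrt n$ in Proposition~\ref{pro:main} is the correct one. This follows from an interpolation like that used by Alman and Williams~\cite{AlmWil} to show that Sylvester's Hadamard matrices are not rigid. Let $w$ be the sum $u_1v_1+\cdots+u_{n/2}v_{n/2}$, taken in the integers, write $z=\ceil{n/8-k/2}$, and put
\[
p=(-1)^z\sum_{i=0}^k(-2)^i\binom{w-z}{i}.
\]
Since $\binom{w-z}{i}$ is an integer combination of products of at most $2i$ coordinates, we have $p\in R_k$. The binomial theorem gives $p=(-1)^{I_n}$ whenever $z\le w\le z+k$. By Hoeffding's inequality, the proportion of the remaining points is at most $2\exp(-k^2/n)$.
\end{remark}

We prove Proposition~\ref{pro:main} by expressing the number of exceptional points as the rank of a matrix. All matrices in the next two lemmas have rows and columns indexed by $\FF_2^n$, and ranks are taken over $\QQ$. Let $H=(\chi_a(b))_{a,b}$ be Sylvester's Hadamard matrix and put
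\[
M(f)=\big(\hat f(a+b)\big)_{a,b}.
\]
The following fact is standard (see~\cite{BerCod}, for example).

\begin{lemma}
\label{lem:support}
The rank of $M(f)$ is the number of points at which $f$ is nonzero.
\end{lemma}
\begin{proof}
We have $M(f)=2^{-n}HDH$, where $D$ is the diagonal matrix containing the values of $f$, and $H$ is invertible.
\end{proof}

The next lemma rests on the classical Smith normal form of $H$.

\begin{lemma}
\label{lem:smith}
Let $j$ be a positive integer. Then every integer matrix that is congruent to $H$ modulo $2^j$ has rank at least $\sum_{0\le i<j}\binom ni$.
\end{lemma}
\begin{proof}
The matrix $H$ is the $n$-th Kronecker power of
\[
\begin{pmatrix}1&1\\1&-1\end{pmatrix}=\begin{pmatrix}1&0\\1&1\end{pmatrix}\begin{pmatrix}1&0\\0&-2\end{pmatrix}\begin{pmatrix}1&1\\0&1\end{pmatrix}.
\]
Hence $H=U\Delta V$, where $U$ and $V$ are integer matrices of determinant $1$ and $\Delta$ is diagonal with entry $(-2)^{\wt(a)}$ in row $a$. Here $\wt(a)$ is the Hamming weight of $a$. If $B\equiv H\pmod{2^j}$, then
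\[
U^{-1}BV^{-1}=\Delta+2^jE
\]
for some integer matrix $E$. Take the submatrix formed by the rows and columns of weight less than $j$, and divide its row $a$ by $(-2)^{\wt(a)}$. The result is an integer matrix congruent to the identity matrix modulo $2$. Its determinant is odd, and so the submatrix is nonsingular.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:main}]
We may assume that $k<n/2$. By Dickson's theorem (see~\cite{Car}), an invertible linear substitution and the addition of an affine function turn $F$ into $I_n$. Since $R_k$ is invariant under such substitutions and under multiplication by $\pm\chi_a$, we may also assume that $F=I_n$.
\par
Write $f=(-1)^F$. For $a=(a',a'')$ with $a',a''\in\FF_2^{n/2}$, put $\overline a=(a'',a')$. Summing first over $u$, we find that
\[
\hat f(a)=\frac1{2^n}\sum_{u,v}(-1)^{u\cdot v+a'\cdot u+a''\cdot v}=2^{-n/2}f(a).
\]
Therefore the $(a,b)$ entry of $2^{n/2}M(f)$ is
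\[
f(a+b)=f(a)f(b)\chi_a(\overline b).
\]
On the other hand, all entries of $2^{n/2}M(p)$ are integers divisible by $2^{n/2-k}$. After changing the signs of some rows and columns and permuting the columns, $2^{n/2}M(f-p)$ thus becomes an integer matrix congruent to $H$ modulo $2^{n/2-k}$. The result follows from Lemmas~\ref{lem:support} and~\ref{lem:smith}.
\end{proof}

We now turn to Theorem~\ref{thm:mm}. Here we do not know the Smith normal form of the relevant matrix, and use instead the following property of Reed-Muller codes. Write $N_j=\sum_{i=0}^j\binom mi$.

\begin{lemma}
\label{lem:random}
Let $0\le j<m/2$ and let $X$ be a uniformly random subset of $\FF_2^m$. Then the space of Boolean functions on $\FF_2^m$ of degree at most $j$ that vanish on $X$ has expected dimension at most $N_j/4$.
\end{lemma}
\begin{proof}
Suppose that the members of a space $W$ of Boolean functions are determined by their values on a set $Y$. Then they are determined by their values on a subset $Y_0$ of $Y$ of size $\dim W$. Those that vanish on $X\cap Y$ form a space of dimension at most $\abs{Y_0\setminus X}$, and this number has mean $(\dim W)/2$.
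\par
The functions of degree at most $j$ form a space of dimension $N_j$ and are determined by their values on any Hamming ball of radius $j$. The two such balls with centres $(0,\dots,0)$ and $(1,\dots,1)$ are disjoint, so their intersections with $X$ are independent. Now apply the observation above to these balls in turn.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mm}]
Write $f=(-1)^F$. We show that every $p\in R_k$ differs from $f$ in at least
\begin{equation}
2^n\bigg(\frac18-\frac{4k+1}{8\sqrt m}\bigg)   \label{eqn:mm}
\end{equation}
points. The theorem then follows from Lemma~\ref{lem:approx} with $t=\ceil{\log_2(sm)}$ and~\eqref{eqn:k}, as before. Let $j$ be the largest integer less than $m/2$. We may assume that $k\le j$, since otherwise~\eqref{eqn:mm} is negative.
\par
The number of points in question is the rank of the linear map given by multiplication by $f-p$. We write this map in the basis
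\[
\psi_{a,S}(u,v)=(-1)^{a\cdot u}\prod_{i\in S}v_i\quad\text{for $a\in\FF_2^\ell$ and $S\subseteq\{1,\dots,m\}$},
\]
where the $v_i$ are viewed as integers. From $(-1)^{v_i}=1-2v_i$ we see that the functions $2^{\abs S}\psi_{a,S}$ form a $\ZZ$-basis of $R_0$. Since $2^{k+\abs S}p\,\psi_{a,S}\in R_0$, the coefficient of $\psi_{b,T}$ in $p\,\psi_{a,S}$ lies in $2^{\abs T-\abs S-k}\ZZ$. Let $B$ be the submatrix formed by the columns $(a,S)$ with $\abs S\le j-k$ and the rows $(b,T)$ with $\abs T>j$. Then $p$ contributes an even integer to each entry of $B$.
\par
The $\ZZ$-span of the $\psi_{a,S}$ consists of all functions
\[
\sum_{a\in\FF_2^\ell}(-1)^{a\cdot u}\,\Phi(a,v)
\]
with integer-valued $\Phi$. Multiplication by $f$ preserves this span and replaces $\Phi(a,v)$ by $(-1)^{\phi(v)}\Phi(a+\pi(v),v)$. Hence $B$ is an integer matrix. Its kernel modulo $2$ is the space $K$ of all $\Phi:\FF_2^\ell\times\FF_2^m\to\FF_2$ such that
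\begin{align*}
v&\mapsto\Phi(a,v)&&\text{has degree at most $j-k$ for each $a\in\FF_2^\ell$},\\
v&\mapsto\Phi(b+\pi(v),v)&&\text{has degree at most $j$ for each $b\in\FF_2^\ell$}.
\end{align*}
\par
Let $Z$ be a uniformly random subset of $\FF_2^\ell$ and let $K_Z$ be the space of all $\Phi\in K$ that vanish on $Z\times\FF_2^m$. By the first condition, $K_Z$ has codimension at most $\abs ZN_{j-k}$ in $K$. For $\Phi\in K_Z$, the function $v\mapsto\Phi(b+\pi(v),v)$ vanishes on
\[
\{v\in\FF_2^m:b+\pi(v)\in Z\},
\]
which is a uniformly random subset of $\FF_2^m$ because $\pi$ is injective. These $2^\ell$ functions determine $\Phi$, so Lemma~\ref{lem:random} shows that the expected dimension of $K_Z$ is at most $2^\ell N_j/4$. Taking expectations, we obtain
\[
\dim K\le2^\ell\big(\tfrac12N_{j-k}+\tfrac14N_j\big).
\]
As $B$ has $2^\ell N_{j-k}$ columns, its rank modulo $2$, and hence also its rank over~$\QQ$, is at least $2^\ell(\tfrac12N_{j-k}-\tfrac14N_j)$. Now~\eqref{eqn:mm} follows from the inequalities $N_{j-k}\ge N_j-k2^m/\sqrt m$ and $N_j\ge2^{m-1}(1-1/\sqrt m)$.
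\end{proof}

It remains to prove Theorem~\ref{thm:degree}, which we reduce to Theorem~\ref{thm:main} using two known results. Put
\[
\norm f=\sum_{a\in\FF_2^n}\abs{\hat f(a)}\quad\text{and}\quad f_a(y)=f(y)f(y+a).
\]
This norm is submultiplicative, is invariant under translations, and does not increase under restriction to an affine subspace. If $f$ takes values in $\{-1,1\}$, then $\norm f\ge1$ and Parseval's identity gives
\begin{equation}
\max_a\,\abs{\hat f(a)}\ge1/\norm f.   \label{eqn:heavy}
\end{equation}
The first result is the polynomial inverse theorem for the Gowers $U^3$ norm, due to Gowers, Green, Manners, and Tao.

\begin{lemma}[\cite{GowGreManTao}]
\label{lem:inverse}
There is an absolute constant $C$ with the following property. If $L\ge2$ and $f:\FF_2^n\to\{-1,1\}$ satisfies
\[
\frac1{2^n}\sum_{a,b\in\FF_2^n}\widehat{f_a}(b)^4\ge\frac1L,
\]
then there is a Boolean function $Q$ of degree at most $2$ such that the mean of $f\cdot(-1)^Q$ has absolute value at least $L^{-C}$.
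\end{lemma}

The second is due to Tsang, Wong, Xie, and Zhang~\cite{TsaWonXieZha}. We include their short argument.

\begin{lemma}
\label{lem:flat}
Define polynomials by $T_1(\lambda)=1$ and $T_e(\lambda)=(\lambda+1)T_{e-1}(2\lambda)$. If $F$ has degree at most $e$ and $\norm{(-1)^F}\le2^\lambda$, then every point lies in an affine subspace of codimension at most $T_e(\lambda)$ on which $F$ is constant.
\end{lemma}
\begin{proof}
This is clear for affine $F$, and we use induction on $e$. Write $f=(-1)^F$. If $F$ is not affine, choose $a$ such that $f_a$ is not constant. The two functions $(f(y)\pm f(y+a))/2$ have sum $f$ and their Fourier transforms have disjoint supports. Hence, for one choice $\sigma$ of the sign, the norm is at most $\norm f/2$. Since $F(y)+F(y+a)$ has degree at most $e-1$ and $\norm{f_a}\le2^{2\lambda}$, we have $f_a=\sigma$ on an affine subspace of codimension at most $T_{e-1}(2\lambda)$. On this subspace $f(y)$ equals $(f(y)+\sigma f(y+a))/2$, and so has norm at most $\norm f/2$.
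\par
After at most $\lambda$ such steps, we reach an affine subspace on which $F$ is affine. Since each $F(y)+F(y+b)$ has degree at most $e-1$, so does the restriction of $F$ to each translate of this subspace. One more application of the induction hypothesis finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
Write $f=(-1)^F$ and call a quantity \emph{small} if it is at most $(\log_2s)^c$ for some $c$ depending only on $e$ and $h$. By~\eqref{eqn:heavy} it suffices to show that $\log_2\norm f$ is small. We do this by induction on $e$, for all $h$ at once. Note that restricting a circuit to an affine subspace increases neither its size nor its depth.
\par
First let $e\le2$, and let $r$ be the rank of the alternating bilinear form associated with $F$. By Dickson's theorem, $\norm f=2^{r/2}$ and $F$ is bent on some subspace of dimension $r$. If $r\ge4$, then Theorem~\ref{thm:main} gives
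\[
\sqrt r\le2\,(3\ceil{\log_2(sr)})^{2h-1}.
\]
Hence $r$ is small.
\par
Now let $e\ge3$. Each function $F(y)+F(y+a)$ has degree at most $e-1$ and lies in $\cC_n(h+2,2s+3)$. Therefore there is a small $\lambda\ge1$ such that $\norm{f_a}\le2^\lambda$ for all $a$. By~\eqref{eqn:heavy} we can apply Lemma~\ref{lem:inverse} with $L=2^{4\lambda}$. We obtain a function $Q$ of degree at most $2$ such that the mean $\mu$ of $g=(-1)^{F+Q}$ satisfies $\abs\mu\ge2^{-4C\lambda}$. Since $Q(y)+Q(y+a)$ is affine, we have $\norm{g_a}=\norm{f_a}$. The identity
\[
\mu\,g=\frac1{2^n}\sum_{a\in\FF_2^n}g_a,
\]
which is used in a similar way in~\cite{BogVio}, then gives $\norm g\le2^{(4C+1)\lambda}$.
\par
By Lemma~\ref{lem:flat}, the function $F+Q$ is constant on an affine subspace of small codimension. The restriction of $F$ to this subspace has degree at most $2$, and so has small rank by the first part of the proof. The same then holds for the restriction of $Q$. Restriction lowers the rank by at most twice the codimension, so the rank $r$ of $Q$ itself is small. We conclude that
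\[
\log_2\norm f\le\log_2\norm g+r/2
\]
is small.
\end{proof}

\end{document}
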